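\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Int}{int}

\title{The LYZ equation below the critical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

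\begin{abstract}
We prove that the critical phase is the exact threshold in the existence theory of the LYZ equation. At every phase $|\theta|<(n-2)\frac\pi2$, on every compact K\"ahler manifold, and for every non-proportional pair of classes admitting a subsolution, the K\"ahler class contains a metric for which there is a subsolution but no smooth solution. This answers negatively the case of a problem of Collins-Jacob-Yau and Li that was left open by Fu-Yau-Zhang. As an application, we show that subcritical solvability is not determined by cohomology. We also construct singular solutions on compact K\"ahler manifolds at all subcritical phases.
\end{abstract}

\maketitle

\section{Introduction}

The Leung-Yau-Zaslow (LYZ) equation, or deformed Hermitian Yang-Mills equation, prescribes the phase of a closed $(1,1)$-form on a K\"ahler manifold. It appeared in \cite{LYZ} as the mirror of the special Lagrangian equation, and in \cite{MMMS} as an equation for supersymmetric branes. Its solvability is expected to reflect a stability condition \cite{CY,Li}.

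Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge3$, and let $\chi$ be a closed real $(1,1)$-form. Write $\chi_u=\chi+\ddb u$, and let $\lambda_k(\chi_u)$ be its eigenvalues with respect to $\omega$. The LYZ equation is
\begin{equation}\label{LYZ}
\theta_\omega(\chi_u):=\sum_{k=1}^n\arctan\lambda_k(\chi_u)=\theta ,
\end{equation}
where the constant $\theta\in(-n\frac\pi2,n\frac\pi2)$ necessarily satisfies
\begin{equation}\label{angle}
\int_M(\omega+\ii\chi)^n\in e^{\ii\theta}\,\R_{>0}.
\end{equation}
Following Yuan \cite{Yuan}, the phase is \emph{supercritical}, \emph{critical} or \emph{subcritical} according as $|\theta|$ is greater than, equal to or less than $(n-2)\frac\pi2$.

We call a smooth function $\underline u$ a \emph{two-sided subsolution} if
\begin{equation}\label{sub}
\theta-\frac\pi2<\sum_{k\ne j}\arctan\lambda_k(\chi_{\underline u})<\theta+\frac\pi2,\qquad 1\le j\le n .
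\end{equation}
The first inequality is the subsolution condition of Collins-Jacob-Yau \cite{CJY}. The second is the same condition for $(-\chi,-\theta)$, and it is automatic when $\theta\ge(n-2)\frac\pi2$. Every solution satisfies both.

Jacob and Yau \cite{JY} began the analytic study of \eqref{LYZ}. At supercritical phases, Collins, Jacob and Yau \cite{CJY} obtained a solution from a subsolution under one further hypothesis, which Lin \cite{Lin} removed. Numerical criteria were proved by Chen \cite{Chen} and by Chu-Lee-Takahashi \cite{CLT}. The problem of solving the equation at the other phases was raised in \cite{CJY} and by Li \cite{Li}. Fu, Yau and Zhang \cite{FYZ} proved that a subsolution gives a solution at the critical phase, and Fu-Li-Zhang-Zhang \cite{FLZZ} then found a numerical criterion there. See Fang-Ma \cite{FM} for a wider class of equations with convex level sets.

Less is known at subcritical phases. Jacob-Sheu \cite{JS} and Jacob \cite{Jacob} gave numerical conditions for solvability with respect to symmetric metrics on certain projective bundles. Chen \cite[Remark 1.10]{Chen} and Charbonneau-Oliveira-Sena-Dias \cite{COS} showed that some particular numerical conditions are not necessary in general.

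In this paper we determine, over the whole range of phases, exactly when the existence theorem holds.

\begin{theorem}\label{main}
Assume \eqref{angle}, and assume that there is a two-sided subsolution for $\omega$. Then the following are equivalent.
\begin{enumerate}[(a)]
\item Equation \eqref{LYZ} has a smooth solution for every K\"ahler form in $[\omega]$.
\item Equation \eqref{LYZ} has a smooth solution for every K\"ahler form in $[\omega]$ that admits a two-sided subsolution.
\item Either $|\theta|\ge(n-2)\frac\pi2$, or $[\chi]\in\R[\omega]$.
\end{enumerate}
\end{theorem}

The implication (c)$\Rightarrow$(a) comes from the works cited above. What is new is (b)$\Rightarrow$(c): at subcritical phases, the analogue of the theorem of Fu-Yau-Zhang fails on every manifold and for every non-proportional pair of classes. It follows from the next result, which says that a subcritical solution can be destroyed by changing the metric in an arbitrarily small ball.

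\begin{theorem}\label{local}
Let $|\theta|<(n-2)\frac\pi2$, let $u$ be a smooth solution of \eqref{LYZ}, and let $x_0$ be a point at which $\chi_u$ is not a multiple of $\omega$. For every neighborhood $\mathcal U$ of $x_0$ and every $\gamma\in(0,\frac\pi2)$ there is $\psi\in C_c^\infty(\mathcal U)$ such that $\omega'=\omega+\ddb\psi$ is K\"ahler and the following hold.
\begin{enumerate}[(i)]
\item There is a two-sided subsolution $\underline u$ for $\omega'$, equal to $u$ outside $\mathcal U$, with $|\theta_{\omega'}(\chi_{\underline u})-\theta|<\gamma$ on $M$.
\item The equation $\theta_{\omega'}(\chi_v)=\theta$ has no viscosity solution. This remains true after $C^0$-small changes of $\omega'$, $\chi$ and $\theta$.
\item There is no $v\in C^2(M)$ for which $\theta_{\omega'}(\chi_v)$ is constant.
\end{enumerate}
\end{theorem}

Fu, Yau and Zhang also asked whether singular solutions exist at subcritical phases. For the special Lagrangian equation in a ball of $\R^n$, such solutions were found by Nadirashvili-Vl\u adu\c t \cite{NV}, Wang-Yuan \cite{WY}, Mooney-Savin \cite{MS} and Mooney-Shankar \cite{MSh}. We give compact examples which have subsolutions.

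\begin{theorem}\label{singular}
Let $M=\mathbb P_{\mathbb P^1\times\mathbb P^1}(\mathcal O\oplus\mathcal O(1,-1))\times(\mathbb P^1)^{n-3}$ and $|\theta|<(n-2)\frac\pi2$. There are $\omega$ and $\chi$ on $M$ satisfying \eqref{angle} such that \eqref{LYZ} has a two-sided subsolution and a viscosity solution in $C^{1,1/3}(M)\setminus C^2(M)$, but no smooth solution.
\end{theorem}

We outline the proof of Theorem \ref{local}. The obstruction is a continuous function whose phase is larger than $\theta$ everywhere, in the sense of smooth functions touching it from below. We build it from a local model on $\C^n$, which we call a source. This consists of a compactly supported change of a flat metric and a function of phase larger than $\theta$ that behaves like $+|z|^{2-2n}$ far away.

We first construct a source for one constant solution with a very large eigenvalue. The function is a partial Legendre transform of a function which fails to be convex on a small set. Producing singularities by a rotation or a Legendre transform is the idea of \cite{NV,WY,MS}, and our limiting eigenvalues are those at the semiconvexity threshold of \cite{MSh}. Those examples are local. Our main task is to join such a singularity to a constant solution, with a metric that is K\"ahler and is flat outside a compact set. We then show that the constant solutions having a source form an open and closed subset of the non-scalar ones. Hence a source can be inserted at $x_0$.

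The following applications show that no numerical criterion can be valid for all K\"ahler metrics at a subcritical phase.

\begin{corollary}\label{cor1}
Suppose $h^{1,1}(M)\ge2$ and $|\theta|<(n-2)\frac\pi2$. For every K\"ahler form $\omega$ there are $\chi$ and a K\"ahler form $\omega'\in[\omega]$ such that \eqref{LYZ} is solvable for $\omega$ but not for $\omega'$.
\end{corollary}

\begin{corollary}\label{cor2}
There are a line bundle $L$ on an abelian threefold and two cohomologous K\"ahler forms such that $c_1(L)$ contains a smooth form of constant phase for the first but not for the second.
\end{corollary}

Thus solvability for a line bundle cannot be equivalent, for all K\"ahler metrics, to a stability condition that depends on the metric only through its class.

Section 2 contains the preliminaries and the definition of a source. In Section 3 we construct one source. In Section 4 we obtain all the others and prove Theorems \ref{main} and \ref{local}. The corollaries and Theorem \ref{singular} are proved in Section 5, and Section 6 lists two questions.

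\section{Preliminaries}

We first state the known results. They are used only for (c)$\Rightarrow$(a) in Theorem \ref{main}. Negative phases reduce to positive ones by the symmetry
\begin{equation}\label{sym}
(\chi,u,\theta)\mapsto(-\chi,-u,-\theta).
\end{equation}

\begin{theorem}\label{known}
Assume \eqref{angle} and $(n-2)\frac\pi2\le|\theta|<n\frac\pi2$.
\begin{enumerate}[(i)]
\item If there is a two-sided subsolution, then \eqref{LYZ} has a smooth solution (\cite{CJY,Lin} at supercritical phases, \cite[Theorem 1.1]{FYZ} at the critical phase).
\item Smooth solvability of \eqref{LYZ} depends only on $[\omega]$, $[\chi]$ and $\theta$ (by the numerical criteria \cite[Theorem 1.7]{Chen} and \cite[Theorem 1.3]{FLZZ}, respectively).
\end{enumerate}
\end{theorem}

Let $\mathcal P$ be the convex set of matrices $Z=X+\ii Y$ with $X,Y$ Hermitian and $X>0$. Let $\lambda_j(Z)$ be the eigenvalues of $X^{-1}Y$, and set $\Theta(Z)=\sum_j\arctan\lambda_j(Z)$. In any frame, a pair $(\omega,\chi)$ is given by the matrix $Z$ of $\omega+\ii\chi$, and $\theta_\omega(\chi)=\Theta(Z)$. Conversely, $Z\in\mathcal P$ defines a pair $(\omega_Z,\chi_Z)$ of constant forms on $\C^n$. We write $\HH f=(f_{j\bar k})$ for the complex Hessian.

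\begin{lemma}\label{algebra}
\begin{enumerate}[(i)]
\item $\Theta$ is a continuous branch of $\arg\det$ on $\mathcal P$, and is nondecreasing in $Y$.
\item The Schur complement $Z/Z_{11}$ has positive definite Hermitian part, and $\Theta(Z)=\arg Z_{11}+\Theta(Z/Z_{11})$.
\item If $\pm(X'-X)\le\delta X$ and $\pm(Y'-Y)\le\delta X$ with $\delta\le\frac12$, then $|\Theta(Z')-\Theta(Z)|\le C(n)\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $\det Z=\det X\prod_j(1+\ii\lambda_j)$ and the min-max principle. For (ii), given $\xi'$, choose $\xi=(\xi_1,\xi')$ so that the first entry of $Z\xi$ vanishes. Then $\xi'^*(Z/Z_{11})\xi'=\xi^*Z\xi$, which gives the positivity. The two sides of the identity are continuous branches of $\arg\det Z$ that agree at $Z=I$. For (iii), min-max gives $\lambda_j'=\kappa_j(\lambda_j+\delta_j)$ with $|\delta_j|\le\delta$ and $|\log\kappa_j|\le2\delta$. Now use $|\arctan\kappa\lambda-\arctan\lambda|\le\frac12|\log\kappa|$.
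\end{proof}

Note that (iii) needs no bound on $Y$.

A continuous function $v$ is a viscosity supersolution of \eqref{LYZ} if $\theta_\omega(\chi_g)(x)\le\theta$ whenever a smooth $g$ touches $v$ from below at $x$. It is a viscosity solution if, in addition, the opposite inequality holds whenever $g$ touches $v$ from above.

By \eqref{sym}, it suffices to prove Theorem \ref{local} for $\theta\le0$. Until that proof is complete we fix
\[
-(n-2)\frac\pi2<\theta\le0,\qquad 0<\gamma<\frac\pi2,
\]
and we set
\[
\mathcal C=\Bigl\{Z\in\mathcal P:\ |\Theta(Z)-\theta|<\gamma,\ \ |\Theta(Z)-\arctan\lambda_j(Z)-\theta|<\frac\pi2\ \text{ for all }j\Bigr\}.
\]
This is an open set containing $\{\Theta=\theta\}$.

\begin{definition}
A continuous function $w$ on a complex manifold is a \emph{barrier} for $(\omega,\chi)$ if for every compact set there is $\delta>0$ with the following property. At each point $x$ of the set there is a smooth function $g$, defined near $x$, such that $g\le w$, $g(x)=w(x)$ and $\theta_\omega(\chi_g)(x)\ge\theta+\delta$.
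\end{definition}

\begin{definition}
Let $\Theta(Z)=\theta$. A \emph{source} for $Z$ consists of nonempty bounded open sets $\Omega_1\Subset\Omega_2\subset\C^n$, real functions $\psi,v\in C_c^\infty(\Omega_1)$, and a continuous function $w$ on a neighborhood of $\overline\Omega_2$, such that
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item $Z+\HH(\psi+\ii v)\in\mathcal C$ everywhere;
\item $w$ is a barrier for $(\omega_Z+\ddb\psi,\chi_Z)$;
\item $w>0$ on $\partial\Omega_1$ and $w<0$ on $\partial\Omega_2$.
\end{enumerate}
\end{definition}

Having a source is invariant under linear changes of coordinates. By Lemma \ref{algebra}(iii), it is also an open condition on $Z\in\{\Theta=\theta\}$. The next lemma inserts a source into a solution.

\begin{lemma}\label{insert}
Let $\theta_\omega(\chi)=\theta$ on a K\"ahler manifold, not necessarily compact. Suppose that the matrix of $(\omega,\chi)$ at $x_0$ has a source, and let $\mathcal U$ be a neighborhood of $x_0$. Then there are $\hat\psi,\hat v\in C_c^\infty(\mathcal U)$, $\hat w\in C^0_c(\mathcal U)$, a nonempty open set $O\Subset\mathcal U$ and $\eta>0$ such that:
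\begin{enumerate}[(i)]
\item $\omega'=\omega+\ddb\hat\psi$ is K\"ahler, and $(\omega',\chi_{\hat v})$ takes values in $\mathcal C$;
\item $\hat w$ is a barrier for $(\omega',\tilde\chi)$ whenever $\tilde\chi$ is smooth, $|\tilde\chi-\chi|_\omega\le\eta$ on $\mathcal U$, and $\theta_\omega(\tilde\chi)>\theta$ outside $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take coordinates centered at $x_0$, and a source for the matrix $Z$ of $(\omega,\chi)$ at $0$. Let $\tilde w$ equal $w$ on $\overline\Omega_1$, $\max(w,0)$ on $\Omega_2\setminus\overline\Omega_1$, and $0$ elsewhere. It is continuous by (S3). Define $\hat\psi,\hat v,\hat w$ from $\psi,v,\tilde w$ by the scaling $f\mapsto\rho^2f(\cdot/\rho)$, and put $O=\rho\Omega_1$. On $\rho\overline\Omega_2$ the matrix of $(\omega,\chi)$ differs from $Z$ by at most $C\rho$. So (i) follows from (S1) for small $\rho$.

Near a point of $\overline\Omega_1\cup(\Omega_2\cap\{w>0\})$ we have $\tilde w=w$. There we use the rescaled test functions from (S2). By Lemma \ref{algebra}(iii), their phases for $(\omega',\tilde\chi)$ exceed $\theta$ by a fixed amount if $\rho$ and $\eta$ are small. Any other point corresponds to a point $x\notin O$ such that $\hat w(x)=0$, while $\hat w\ge0$ and $\omega'=\omega$ near $x$. There we take $g=0$.
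\end{proof}

\section{Construction of a source}

Put $m=n-1\ge2$. For small $\ep\ge0$ define $b_\ep$ by
\[
\frac\pi2-\arctan\ep-m\arctan b_\ep=\theta .
\]
Since $0<\frac\pi2-\theta<m\frac\pi2$, this is a smooth function of $\ep$, and $b:=b_0>0$. For $\ep>0$ the matrix
\[
Z_\ep=\diag\bigl(\ep^2+\ii\ep,\ (1+\ii b_\ep)^{-1}I_m\bigr)
\]
has eigenvalues $\lambda(Z_\ep)=(\ep^{-1},-b_\ep,\dots,-b_\ep)$ and phase $\theta$. The aim of this section is the following.

\begin{proposition}\label{one}
For all small $\ep>0$, the matrix $Z_\ep$ has a source.
\end{proposition}

Write $z=(z_1,z')$ and $s=\log|z_1|^2$. Greek indices refer to $z'\in\C^m$. We denote by $\HH'$ the complex Hessian in $z'$, and $\Delta'=\tr\HH'$. For real functions $\Phi,U$ of $(s,z')$ we consider
\[
Z(\Phi,U)=Z_\ep+\HH\bigl(\ep^2(\Phi-|z_1|^2)+\ii\ep(U-|z_1|^2)\bigr).
\]
Given a smooth function $V(y,z')$, define the following functions of $(y,z')$:
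\begin{equation}\label{dict}
p=V_y,\quad q=V_{yy},\quad\Psi=\Phi(p,z'),\quad\tau=\Phi_s(p,z'),\quad T=\HH'\Psi-\tau\HH'p .
\end{equation}
Near a point where $q>0$, the \emph{local Legendre transform} $U$ of $V$ is defined by $U(p,z')=yp-V$.

\begin{lemma}\label{phase}
For this $U$, in the frame $e_1=z_1\partial_1$, $e_\alpha=\partial_\alpha+p_\alpha e_1$ at $s=p$, we have
\begin{equation}\label{matrix}
Z(\Phi,U)=\begin{pmatrix}\ep^2\Phi_{ss}+\ii\ep/q&\ep^2\tau_{\bar\beta}\\ \ep^2\tau_\alpha&(1+\ii b_\ep)^{-1}I+\ep^2T-\ii\ep\HH'V\end{pmatrix}.
\end{equation}
The formula for the Hermitian part holds whatever the sign of $q$. If this part is positive definite and $\ep$ is small, then
\begin{equation}\label{expansion}
\Theta(Z(\Phi,U))=\theta+\ep(1-\tau_y-\Delta'V)+\ep^2b\,(|\HH'V|^2+\tr T)+O(\ep^3),
\end{equation}
uniformly as long as $\tau_y$, $T$, $\HH'V$ and $q\sum_\alpha|\tau_\alpha|^2$ stay bounded.
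\end{lemma}

\begin{proof}
By the chain rule, the entries of $\HH\Phi$ in this frame are $\Phi_{ss}$, $\tau_\alpha$, $\tau_{\bar\beta}$ and $T$. For $U$, the roles of $\tau$ and $\Psi$ are played by $y$ and $yp-V$. Hence $\HH U=\diag(1/q,-\HH'V)$, which gives \eqref{matrix}.

Since $\tau_y=q\Phi_{ss}$, the first entry has argument $\frac\pi2-\arctan(\ep\tau_y)$. Its Schur complement is
\[
(1+\ii b_\ep)^{-1}\bigl(I+(1+\ii b_\ep)(\ep^2T-\ii\ep\HH'V)+O(\ep^3)\bigr).
\]
Expanding $\operatorname{Im}\log\det$ to second order and using Lemma \ref{algebra}(ii) gives \eqref{expansion}.
\end{proof}

We first make the term of order $\ep$ vanish. In the original variables this is the equation $U_{ss}(1+\Delta'U)-\sum_\alpha|U_{s\alpha}|^2=\Phi_{ss}$ studied by Donaldson \cite{Don}. The flat solution $\Phi=U=|z_1|^2$ corresponds to $V=y\log y-y$ and $\tau=\Psi=y$. We need a compactly supported modification of it which degenerates on an open set. Let $\Pi=(0,\infty)\times\C^m$.

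\begin{lemma}\label{first}
There are smooth functions $V_0,\tau_0$ on $\Pi$, radial in $z'$, such that
\[
p_0=\partial_yV_0,\qquad q_0=\partial_y^2V_0,\qquad Q_0=\partial_y\tau_0,\qquad \Psi_0=\int_0^y\tau_0q_0\,dy
\]
satisfy the following.
\begin{enumerate}[(i)]
\item $Q_0=1-\Delta'V_0$, $q_0\ge0$ and $Q_0\ge0$.
\item $q_0=Q_0=0$ near a point $x_*=(1,z'_*)$, and $\HH'p_0(x_*)\neq0$.
\item $V_0-(y\log y-y)$, $\tau_0-y$ and $\Psi_0-y$ have compact support in $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take
\[
V_0=y\log y-y+\sum_{j=1}^3a_j'(y)h_j(z'),\qquad\tau_0=y-\sum_{j=1}^3a_j(y)\Delta'h_j(z'),
\]
with $a_j\in C_c^\infty(0,\infty)$ and radial $h_j\in C_c^\infty(\C^m)$. Then $Q_0=1-\Delta'V_0$.

Let $0\le\beta\le1$ be a bump function supported in a short interval about $1$, and equal to $1$ exactly on a closed interval $J$ with $1\in\Int J$. Fix $\rho_1,\dots,\rho_4\in C_c^\infty(2,3)$ dual to $1,y,y^2,y^2\log y$ under integration. Choose $c_k$ so that $-\beta/y+\sum c_k\rho_k$ is orthogonal to these four functions. It then equals $a_1'''$ for some $a_1\in C_c^\infty(0,\infty)$ with $\int a_1/y=0$. The $c_k$ are small if $\supp\beta$ is short. So we may assume that
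\[
P:=1/y+a_1'''\ge0,\qquad\{P=0\}=J .
\]

Choose $a_3$ with $a_3'=y-1$ near $J$ and $\int a_3P=0$. Then choose $a_2$ with $a_2'=1$ near $\supp a_3$, $|a_2'|\le1$ and $\int a_2P=0$. The last condition can be arranged by adding a multiple of $\rho(y/l)$, for a bump function $\rho\geq0$ and large $l$. Indeed, $\int\rho(y/l)\,dy/y$ does not depend on $l$, while the derivative is $O(1/l)$. Both $a_2'''$ and $a_3'''$ vanish near $J$, and integration by parts gives
\begin{equation}\label{orth}
\int a_ja_j'''=0,\qquad\int a_2a_3'''=-\int a_3a_2'''=0 .
\end{equation}

Take a radial function in $C_c^\infty(\C^m)$ with integral zero, equal to $1$ on a closed annulus $\mathcal A$, and of modulus less than $1$ elsewhere. By Newton's theorem it equals $\Delta'h_2$ for a compactly supported radial $h_2$. Replacing $h_2$ by $t^2h_2(\cdot/t)$ and $\mathcal A$ by $t\mathcal A$ with $t$ small, we get $|a_2'''h_2|\le P/2$. Let $h_3$ be a positive multiple of a function equal to $|z'|^{2-2m}$ near $\mathcal A$. Since $\Delta'h_3=0$ near $\mathcal A$, a small multiple satisfies
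\[
|a_3'''h_3|\le P/2,\qquad|a_3'\Delta'h_3|\le1-|\Delta'h_2| .
\]
Finally, let $0\le h_1\le1$ equal $1$ near $S=\supp h_2\cup\supp h_3$ and vary so slowly that $|a_1'\Delta'h_1|\le1$.

For $z'\notin S$ we have $q_0=(1-h_1)/y+h_1P$ and $Q_0=1-a_1'\Delta'h_1$. For $z'\in S$ we have
\[
q_0=P+a_2'''h_2+a_3'''h_3,\qquad Q_0=1-a_2'\Delta'h_2-a_3'\Delta'h_3 .
\]
This proves (i). On $J\times\mathcal A$ both functions vanish, and $\HH'p_0=\HH'h_3\ne0$ because $m\ge2$. This proves (ii). For (iii), note that $\int ya_j'''=0$, so
\[
\int_0^\infty(\tau_0q_0-1)\,dy=-\sum_j\Delta'h_j\int_0^\infty a_jq_0\,dy .
\]
Each term vanishes by \eqref{orth} and $\int a_1/y=\int a_2P=\int a_3P=0$.
\end{proof}

The contribution of these data to the term of order $\ep^2$ in \eqref{expansion} is
\[
R=b\,(|\HH'V_0|^2+\Delta'\Psi_0-\tau_0\Delta'p_0)\in C_c^\infty(\Pi).
\]
Integrating by parts, we have
\[
\int_\Pi|\HH'V_0|^2=\int_\Pi(\Delta'V_0)^2,\qquad-\int_\Pi\tau_0\Delta'p_0=\int_\Pi Q_0\Delta'V_0=-\int_\Pi(\Delta'V_0)^2 .
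\]
Thus $\int_\Pi R=0$. As $R$ is radial in $z'$, there is $W\in C_c^\infty(\C^m)$ with
\begin{equation}\label{W}
\Delta'W=\int_0^\infty R\,dy .
\end{equation}
Near $x_*$ the functions $p_0,\tau_0,\Psi_0$ do not depend on $y$. Therefore
\begin{equation}\label{key}
R_{yy}(x_*)=2b\,|\HH'p_0(x_*)|^2>0 .
\end{equation}
This sign allows $V$ to lose convexity at an interior point, as we now show.

A \emph{box} will mean the product of a compact interval in $(0,\infty)$ and a closed ball in $\C^m$. Fix a box $\Sigma$ whose interior contains the supports in Lemma \ref{first}(iii). Put $\Lambda=\partial_y^2+\Delta'$.

\begin{lemma}\label{core}
There are a box $D=[y_1,y_2]\times B\subset\Int\Sigma$ centered at $x_*$, on which $q_0=Q_0=0$, and a function $V_*\in C_c^\infty(\Pi)$, such that
\[
q_*=\partial_y^2V_*\qquad\text{and}\qquad Q_*=R-\Delta'V_*
\]
agree on $D$, vanish at $x_*$, and are positive on $\Sigma\setminus\{x_*\}$.
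\end{lemma}

\begin{proof}
Solve $\Lambda V=R$ near $x_*$, and let $P_2$ be the quadratic Taylor polynomial of $V_{yy}$ at $x_*$. Then $\Lambda P_2=R_{yy}(x_*)$. By \eqref{key}, $c|x-x_*|^2-P_2$ is $\Lambda$-harmonic for some $c>0$. Every $\Lambda$-harmonic polynomial is the image of another under $\partial_y^2$, since $\partial_y^2$ acts as $-\Delta'$ on the Cauchy data at $y=1$, and $\Delta'$ is surjective on polynomials. So we may assume that
\[
V_{yy}=c|x-x_*|^2+O(|x-x_*|^3).
\]
Choose small boxes $D\subset\Int D'$ centered at $x_*$, such that $V_{yy}=R-\Delta'V>0$ on $D'\setminus\{x_*\}$. Extend $V$ smoothly from $D'$ to $\Pi$.

Let $\mu(y)$ vanish on $[y_1,y_2]$, with $\mu,\mu''>0$ elsewhere. Let $\nu(z')$ vanish on $B$, with $\nu,\Delta'\nu>0$ elsewhere. For large $C$, the function $f=\mu(C-|z'|^2)+\nu(y^2-C)$ vanishes on $D$, and on $\Sigma\setminus D$ it satisfies
\[
f_{yy}=\mu''(C-|z'|^2)+2\nu>0,\qquad-\Delta'f=m\mu+(C-y^2)\Delta'\nu>0 .
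\]
Add a large multiple of $f$ to $V$, and cut off outside $\Sigma$.
\end{proof}

We next perturb $V_*$ so that it is not convex. The function $E$ below will be the coefficient of $\ep^2$ in the phase. It has negative integral, but it is negative only where convexity fails, and the Legendre transform will not see that set.

\begin{lemma}\label{second}
There are smooth functions $V_1,E,G$ on $[0,\infty)\times\C^m$, a function $k\in C_c^\infty(\Int D)$ and a box $K\subset\Int D$ such that
\[
p_1=\partial_yV_1,\qquad q_1=\partial_y^2V_1,\qquad Q_1=R-E-\Delta'V_1,\qquad\tau_1=\int_0^yQ_1\,dy
\]
satisfy the following.
\begin{enumerate}[(i)]
\item $q_1=Q_1$ on $D$, and $q_1,Q_1>0$ on $\Sigma\setminus\Int D$.
\item $p_1(y_1,z')<p_1(y,z')<p_1(y_2,z')$ for $y_1<y<y_2$ and $z'\in B$.
\item $q_1+k_{yy}>0$ and $q_1+E-\Delta'k>0$ on $D$.
\item $q_1<0$ on $K$, and $E$ is a positive multiple of $e^{-y-|z'|^2}$ outside $K$.
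\item $V_1=-G$ and $\tau_1=yp_1$ outside a compact subset of $\Pi$.
\item $G(|z_1|^2,z')$ is bounded in $C^2(\C^n)$, is positive for large $|z|$, and tends to $0$ at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_0=(y-1)^2-\frac2m|z'-z'_*|^2$, so that $\partial_y^2k_0=-\Delta'k_0=2$. Take $k_1\in C_c^\infty(\Pi)$ equal to $k_0$ on $\Sigma$, and $k_2\in C_c^\infty(\Int D)$ equal to $k_0$ near $x_*$. Put $V_\delta=V_*-\delta k_1$ and $k=2\delta k_2$.

For small $\delta>0$, the inequalities in (i)--(iii) hold with $(V_\delta,0)$ in place of $(V_1,E)$. For (ii), use that $q_*\ge0$ on $D$ and $q_*>0$ near the faces $y=y_1,y_2$. For (iii), note that both expressions equal $q_*+2\delta$ near $x_*$ and are $q_*+O(\delta)$ elsewhere. Fix such a $\delta$, and a box $K\subset\Int D$ centered at $x_*$ on which $\partial_y^2V_\delta=q_*-2\delta<0$. All these inequalities persist when $V_1-V_\delta$ and $E$ are small in $C^2(\Sigma)$.

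Regard functions of $(y,z')$ as functions on $\C^n$ through $y=|z_1|^2$. Then $\sum_j\partial_j\partial_{\bar j}=\partial_yy\partial_y+\Delta'$. Let $E_0$ be $e^{-|z|^2}$ minus a bump function supported in $K$, so large that $\int_{\C^n}E_0<0$. Its Newtonian potential $G_0$ solves $(y\partial_yG_0)_y+\Delta'G_0=E_0$, is smooth in $(y,z')$ up to $y=0$, and satisfies (vi). Choose $\tilde V$ with $\Lambda\tilde V=-E_0$ on $D$ and $\tilde V+G_0\in C_c^\infty(\Pi)$. Let $\rho(y)$ be a bump function of integral $1$ supported to the right of $\Sigma$. For small $\sigma>0$ put
\[
E=\sigma E_0,\quad G=\sigma G_0,\quad V_1=V_\delta+\sigma\tilde V+\rho(y)\Bigl(W-\int_0^\infty(V_\delta+\sigma\tilde V+G)\,dy\Bigr).
\]
Then $\Lambda V_1=R-E$ on $D$, and (i)--(iv) hold. Moreover $V_1+G\in C_c^\infty(\Pi)$ and $\int_0^\infty(V_1+G)\,dy=W$. Hence
\[
Q_1+(yG_y)_y=R-\Delta'(V_1+G)
\]
has compact support, and its integral in $y$ vanishes by \eqref{W}. So $\tau_1+yG_y$ has compact support in $\Pi$, which proves (v).
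\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
All the data above are now fixed. Constants are independent of $\ep$, and error terms are uniform on bounded subsets of $[0,\infty)\times\C^m$.

\textbf{Step 1: the metric.}
Choose a box $\Sigma_1\supset\Sigma$ outside which the identities of Lemma \ref{second}(v) hold. Let $\zeta$ be a cutoff function equal to $1$ on $\Sigma_1$ and supported in a box $\Sigma_2$. Define
\[
V=V_0+\ep V_1,\qquad\tau=\zeta(\tau_0+\ep\tau_1)+(1-\zeta)e^{p},\qquad\Psi=\int_0^y\tau q\,dy ,
\]
where $p=V_y$ and $q=V_{yy}$. Outside $\Sigma_1$ we have $e^p=ye^{\ep p_1}$. Thus $\tau=\tau_0+\ep\tau_1+O(\ep^2)$ and $\Psi=\Psi_0+O(\ep)$, together with all derivatives. By Lemmas \ref{first} and \ref{second},
\begin{equation}\label{regions}
\begin{aligned}
&q=\tau_y=\ep q_1&&\text{on }D,\\
&q\ge c\ep,\quad\tau_y\ge c\ep&&\text{on }\Sigma\setminus\Int D,\\
&yq=1+O(\ep),\quad\tau_y=1+O(\ep),\quad p=\log y+O(\ep)&&\text{outside }\Sigma.
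\end{aligned}
\end{equation}
The last line is uniform on all of $\Pi\setminus\Sigma$, since $G_y$ and $yG_{yy}$ are bounded by Lemma \ref{second}(vi).

Consider the surjective map $F(y,z')=(p,z')$ from $\Pi$ to $\R\times\C^m$. It is a local diffeomorphism outside $\Int D$. By \eqref{regions} and Lemma \ref{second}(ii), the set $F(\Int D)$ is open, and two distinct points with the same image both lie in $\Int D$. On $D$ we have $\tau_y=p_y$, so
\begin{equation}\label{quadratic}
\tau=p+c_1(z'),\qquad\Psi=\tfrac12p^2+c_1(z')p+c_0(z')\qquad\text{on }D,
\end{equation}
where $c_0,c_1$ are smooth in $(z',\ep)$. Therefore $\Phi\circ F=\Psi$ defines a single-valued smooth function $\Phi$ on $\R\times\C^m$, and $\Phi_s\circ F=\tau$, in agreement with \eqref{dict}. We have $\Phi_{ss}=1$ on $F(D)$, and $\Phi_{ss}=\tau_y/q$ elsewhere.

Write $\Sigma_2=[y_-,y_+]\times B_2$. If $y<y_-$ or $z'\notin B_2$, then $\Phi=e^s$. If $y>y_+$, then $\Phi=e^s+\ep r_\ep(z')$. By Lemma \ref{first}(iii), the function $r_\ep$ is bounded with all its derivatives, and it is supported in $B_2$. We now remove this term.

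Fix $s_-<\log y_-$, $s_+>\log y_+$, and $\bar r\in C_c^\infty(\C^m)$ with $\bar r\ge|r_\ep|$ for all small $\ep$. For any $\eta>0$ there is a smooth function $\kappa$, equal to $0$ on $(-\infty,0]$ and to $1$ near $+\infty$, with $\kappa''\le\eta$ on $[0,1]$ and $\kappa''\le0$ elsewhere. Put
\[
\varrho(s,z')=\bar r\,\bigl(\kappa(s_--s)-1\bigr)+(\bar r-r_\ep)\,\kappa(s-s_+).
\]
This equals $0$ for $s\ll0$, $-\bar r$ for $s_-\le s\le s_+$, and $-r_\ep$ for $s\gg0$. Also $\varrho_{ss}\le2\eta\bar r$ for $s\in[s_--1,s_-]\cup[s_+,s_++1]$, and $\varrho_{ss}\le0$ elsewhere. By Lemma \ref{second}(iv) we can fix $\eta$ so small that, for all small $\ep$,
\begin{equation}\label{slack}
(e^{-s}\varrho_{ss})\circ F\le E/2\qquad\text{outside }K .
\end{equation}
Replace $\Phi$ by $\Phi+\ep\varrho$, and redefine $\tau,\Psi,T$ by \eqref{dict}. This adds $\ep e^{-s}\varrho_{ss}+O(\ep^2)$ to $\tau_y$ and $O(\ep)$ to $T$. In \eqref{quadratic} it changes only $c_0$.

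Now $\psi=\ep^2(\Phi-|z_1|^2)$ is supported in a fixed compact subset of $\{z_1\ne0\}$, on which $\Phi_{ss}\ge c\ep$. In the Hermitian part of \eqref{matrix}, the Schur complement of the first entry is
\begin{equation}\label{positive}
(1+b_\ep^2)^{-1}I+\ep^2T-\ep^2\Phi_{ss}^{-1}(\tau_\alpha\tau_{\bar\beta})=(1+b^2)^{-1}I+O(\ep).
\end{equation}
Hence $\omega_{Z_\ep}+\ddb\psi$ is a K\"ahler form on $\C^n$.

\textbf{Step 2: the barrier.}
Define the continuous function
\[
U(s,z')=\max_{y>0}\,\bigl(sy-V(y,z')\bigr).
\]
Outside $F(D)$ the critical point is unique, and $U$ is the local Legendre transform of $V$. For small $y$ we have $|z_1|^2=ye^{\ep p_1}$ and $U=y+\ep(yp_1-V_1)$. So $U$ is smooth across $z_1=0$. On bounded subsets of $\C^n$ outside $F(\Sigma_2)$, Lemma \ref{second}(v) gives
\begin{equation}\label{far}
U=|z_1|^2+\ep G(|z_1|^2,z')+O(\ep^2)\qquad\text{in }C^2 .
\end{equation}

Given $(s,z')$, let $\hat y$ be a maximizer. At $(\hat y,z')$ we have $p=s$ and $q\ge0$, so this point is not in $K$. Suppose first that $q>0$ there. The local Legendre transform $\tilde U$ of $V$ then touches $U$ from below at $(s,z')$. We substitute $Q_0=1-\Delta'V_0$ and $Q_1=R-E-\Delta'V_1$ into \eqref{expansion}, and use \eqref{slack}, to obtain
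\begin{equation}\label{gain}
\Theta(Z(\Phi,\tilde U))-\theta=\ep^2(E-e^{-s}\varrho_{ss})+O(\ep^3)\in[c\ep^2,C\ep^2].
\end{equation}
If $q=0$, then the point lies in $D$, where $\Phi_{ss}=1$ and $\tau_y=q=0$. In this case let $\tilde U$ be the local Legendre transform of $V+\frac12\ep^2(y-\hat y)^2$. It again touches $U$ from below. At the point, the only change in \eqref{matrix} and \eqref{expansion} is that $q$ and $\tau_y$ become $\ep^2$. So \eqref{gain} still holds. On $z_1=0$ it holds by continuity.

Thus on any fixed ball, $\ep(U-|z_1|^2)$ is a barrier for $(\omega_{Z_\ep}+\ddb\psi,\chi_{Z_\ep})$ once $\ep$ is small.

\textbf{Step 3: the subsolution.}
Let $\underline V=V+\ep k$. By Lemma \ref{second}(iii) we have $\underline V_{yy}>0$ everywhere, so its Legendre transform $\underline U$ is smooth on $\C^n$. We claim that $\underline Z=Z(\Phi,\underline U)$ lies in $\mathcal C$ on any fixed ball when $\ep$ is small.

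Outside $D$ we have $\underline V=V$, and \eqref{gain} applies. On $D$, the function $\underline V_y$ is increasing in $y$ and agrees with $p$ at $y_1$ and $y_2$. Hence $(\underline V_y,z')\in F(D)$, where $\Phi$ is given by \eqref{quadratic}. Passing from $V$ to $\underline V$ therefore adds $\ep k_y$ to $\tau$ and $O(\ep)$ to $T$. By \eqref{expansion},
\[
\Theta(\underline Z)=\theta+\ep^2(E-k_{yy}-\Delta'k)+O(\ep^3)\qquad\text{on }D .
\]
In particular $\Theta(\underline Z)=\theta+O(\ep^2)$ on the whole ball.

Write $\underline Z=X+\ii Y$. By \eqref{matrix} and \eqref{positive}, $Y\ge-C\diag(0,I)$ and $X\ge c\diag(0,I)$. So all $\lambda_j(\underline Z)$ are bounded below independently of $\ep$. This gives $\Theta(\underline Z)-\arctan\lambda_j<\theta+\frac\pi2$.

The remaining inequality $\Theta(\underline Z)-\arctan\lambda_j>\theta-\frac\pi2$ is automatic outside $D$, where $\Theta(\underline Z)>\theta$. On $D$ use the frame $(e_1/\ep,e_\alpha)$, in which
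\[
X=\diag\bigl(1,(1+b^2)^{-1}I\bigr)+O(\ep),\qquad Y=\diag\bigl(\ep^{-2}(q_1+k_{yy})^{-1},\,O(1)\bigr).
\]
It follows that $\frac\pi2-\arctan\lambda_{\max}=\ep^2(q_1+k_{yy})+O(\ep^3)$. Therefore
\[
\Theta(\underline Z)-\arctan\lambda_{\max}-\theta+\frac\pi2=\ep^2(q_1+E-\Delta'k)+O(\ep^3)>0
\]
by Lemma \ref{second}(iii). This proves the claim.

Let $\zeta_1\in C_c^\infty(\C^n)$ be a fixed function equal to $1$ on a ball containing $\supp\psi$ and the set corresponding to $F(\Sigma_2)$. Put $v=\ep\zeta_1(\underline U-|z_1|^2)$. Outside this ball, $\psi=0$ and $\HH v=O(\ep^2)$ by \eqref{far}. There the matrix $Z_\ep+\ii\HH v$ has phase $\theta+O(\ep^2)$ by Lemma \ref{algebra}(ii). Its largest eigenvalue is $\ep^{-1}+O(1)$ and the others are bounded, so it lies in $\mathcal C$. Hence (S1) holds.

\textbf{Step 4: conclusion.}
By Lemma \ref{second}(vi) we can fix balls $\Omega_1\Subset\Omega_2$, independent of $\ep$, with $\supp\zeta_1\subset\Omega_1$ and $\min_{\partial\Omega_1}G>\max_{\partial\Omega_2}G$. For small $\ep$, \eqref{far} shows that $w=\ep(U-|z_1|^2)-c_\ep$ satisfies (S3) for a suitable constant $c_\ep$. Step 2 gives (S2).
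\end{proof}

\section{Propagation of sources and the proof of the main theorems}

Let $\mathcal N$ be the smooth hypersurface of Hermitian matrices $A$ with $\Theta(I+\ii A)=\theta$. Let $\mathcal N^*$ be the complement of its unique scalar element. Each line $A+\R I$ meets $\mathcal N$ exactly once, transversally. So $\mathcal N^*$ is diffeomorphic to the set of nonzero traceless Hermitian matrices, and is connected.

\begin{proposition}\label{all}
For every $A\in\mathcal N^*$, the matrix $I+\ii A$ has a source.
\end{proposition}

For the proof we need entire solutions close to a constant one. Fix $A=\diag(\lambda_1,\dots,\lambda_n)\in\mathcal N^*$ and $Z=I+\ii A$. Set
\[
L=\sum_j\frac{\partial_j\partial_{\bar j}}{1+\lambda_j^2},\qquad L_1=\sum_j\frac{\lambda_j\,\partial_j\partial_{\bar j}}{1+\lambda_j^2}.
\]
For real functions $\psi,w$ write
\[
\mathcal D(\psi,w):=\operatorname{Im}\det\bigl(I+Z^{-1}\HH(\psi+\ii w)\bigr)=Lw-L_1\psi+\mathcal Q(\psi,w).
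\]
Here $\mathcal Q$ is the imaginary part of a linear combination, with constant coefficients, of the principal minors of $\HH(\psi+\ii w)$ of order at least two. When this Hessian is small, $\mathcal D(\psi,w)$ has the same sign as $\Theta(Z+\HH(\psi+\ii w))-\theta$.

Let $\Gamma<0$ be the fundamental solution of $L$, homogeneous of degree $2-2n$. Fix $\alpha\in(0,1)$, and let $\mathcal B$ be the Banach space of real functions on $\C^n$ with norm
\[
\|h\|_{\mathcal B}=\sup_z\,(1+|z|)^{2n+1}\|h\|_{C^\alpha(B_1(z))}.
\]

\begin{lemma}\label{entire}
Let $\mathcal K\subset C_c^\infty(\C^n,\R)$ be a finite-dimensional subspace. For small $(k,f)\in\mathcal K\times\mathcal B$ there is $h\in\mathcal B$, depending smoothly on $(k,f)$ and vanishing at $(0,0)$, such that $w_{k,f}=\Gamma*h$ solves $\mathcal D(Lk,w_{k,f})=f$. Moreover, $w_{k,f}$ is smooth if $f$ is, and
\begin{equation}\label{flux}
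w_{k,f}=\Bigl(\int_{\C^n}f\Bigr)\Gamma+o(|z|^{2-2n})\qquad\text{as }z\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
For $h\in\mathcal B$, elementary estimates of the convolution and the interior Schauder estimate give $\Gamma*h=(\int h)\Gamma+o(|z|^{2-2n})$ and
\begin{equation}\label{decay}
\|\Gamma*h\|_{C^{2,\alpha}(B_1(z))}\le C(1+|z|)^{2-2n}\|h\|_{\mathcal B}.
\end{equation}
Since $n\ge3$, we have $2(2n-2)\ge2n+1$. Hence
\[
(k,h)\mapsto\mathcal D(Lk,\Gamma*h)=h-L_1Lk+\mathcal Q(Lk,\Gamma*h)
\]
is a continuous polynomial map $\mathcal K\times\mathcal B\to\mathcal B$. Its derivative in $h$ at the origin is the identity, so the implicit function theorem gives $h$. The equation is elliptic at $w_{k,f}$, which gives the smoothness.

By Stokes' theorem, $\int\mathcal Q(\psi,w)=0$ if $\psi$ and $w$ have compact support. Cutting off $w_{k,f}$ at a radius tending to infinity, and using \eqref{decay} and dominated convergence, we get $\int\mathcal Q(Lk,w_{k,f})=0$. Thus $\int h=\int f$, and \eqref{flux} follows.
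\end{proof}

The pair with matrix $Z+\HH(Lk+\ii w_{k,0})$ has constant phase $\theta$ on $\C^n$. Let $X+\ii Y$ be its value at the origin, and put $A(k)=X^{-1/2}YX^{-1/2}\in\mathcal N$.

\begin{lemma}\label{reach}
For a suitable $\mathcal K$, the map $k\mapsto A(k)\in\mathcal N$ is a submersion at $k=0$.
\end{lemma}

\begin{proof}
The derivative of $k\mapsto w_{k,0}$ at $0$ is $k\mapsto\Gamma*L_1Lk=L_1k$. So the derivative of $A(\cdot)$ is the restriction to $\mathcal K$ of the linear map
\[
\dot A(k)=\HH(L_1k)(0)-\tfrac12\bigl(A\,\HH(Lk)(0)+\HH(Lk)(0)\,A\bigr)
\]
from $C_c^\infty(\C^n,\R)$ to the hyperplane $T_A\mathcal N$. It suffices to show that this map is onto.

For $\xi\in\C^n$, take $k=\frac1{24}(2\operatorname{Re}\sum_j\xi_jz_j)^4$ near $0$. Then $\HH(Lk)(0)=\ell(\xi)\xi\xi^*$ and $\HH(L_1k)(0)=\ell_1(\xi)\xi\xi^*$, where
\[
\ell(\xi)=\sum_j\frac{|\xi_j|^2}{1+\lambda_j^2},\qquad\ell_1(\xi)=\sum_j\frac{\lambda_j|\xi_j|^2}{1+\lambda_j^2}.
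\]
If a Hermitian matrix $S$ is orthogonal to the image of $\dot A$, then
\[
\ell_1(\xi)\,\xi^*S\xi=\tfrac12\,\ell(\xi)\,\xi^*(AS+SA)\xi\qquad\text{for all }\xi .
\]
The positive definite form $\ell$ is an irreducible real polynomial on $\R^{2n}$. It does not divide $\ell_1$, because $A$ is not scalar. So $\xi^*S\xi$ is a constant multiple of $\ell$. Thus the image of $\dot A$ has codimension at most one among Hermitian matrices, and it equals $T_A\mathcal N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{all}]
Let $\mathcal S$ be the set of $A\in\mathcal N^*$ for which $I+\ii A$ has a source. It is open and unitarily invariant, and it is nonempty by Proposition \ref{one}. We show that it is closed in $\mathcal N^*$.

Let $A\in\mathcal N^*$ be a limit of points of $\mathcal S$. We may assume that $A$ is diagonal. By Lemma \ref{reach}, there is a small $k$ with $A(k)\in\mathcal S$. Apply Lemma \ref{insert} at the origin, with $\mathcal U=B_1(0)$, to the pair
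\[
\omega=\omega_Z+\ddb Lk,\qquad\chi=\chi_Z+\ddb w_{k,0}.
\]
We obtain $\hat\psi,\hat v,\hat w,O,\eta$. Let $f$ be $e^{-|z|^2}$ minus a bump function supported in $O$, so large that $\int f<0$. For small $\sigma>0$, the form $\tilde\chi=\chi_Z+\ddb w_{k,\sigma f}$ is $\eta$-close to $\chi$, and $\theta_\omega(\tilde\chi)>\theta$ outside $O$. So, with $\psi=Lk+\hat\psi$, the function
\[
w=w_{k,\sigma f}+\hat w
\]
is a barrier for $(\omega_Z+\ddb\psi,\chi_Z)$ on $\C^n$.

Let $v$ be $w_{k,0}+\hat v$, cut off at a large radius. Then (S1) holds by Lemma \ref{insert}(i), \eqref{decay} and the openness of $\mathcal C$. By \eqref{flux}, $w$ is positive for large $|z|$ and tends to $0$. Hence there are balls $\Omega_1\Subset\Omega_2$, with $\Omega_1$ containing the supports of $\psi$ and $v$, such that $\min_{\partial\Omega_1}w>\max_{\partial\Omega_2}w$. Subtracting a constant from $w$ gives a source for $Z$. Thus $A\in\mathcal S$, and $\mathcal S=\mathcal N^*$ by connectedness.
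\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We may assume $\theta\le0$ and, after replacing $\chi$ by $\chi_u$, that $u=0$. By Proposition \ref{all}, Lemma \ref{insert} applies at $x_0$. We take $\psi=\hat\psi$ and $\underline u=\hat v$. This gives (i).

Let $\mathcal L$ be the linearization of $v\mapsto\theta_\omega(\chi_v)$ at $0$. It is elliptic and has no zeroth order term. Solve the Dirichlet problem $\mathcal L\varphi=1$ on the complement of a small ball compactly contained in $O$, and extend $\varphi$ smoothly to $M$. For small $\sigma>0$, the form $\tilde\chi=\chi_{\sigma\varphi}$ satisfies the conditions of Lemma \ref{insert}(ii). Hence $w=\hat w+\sigma\varphi$ is a barrier for $(\omega',\chi)$ on all of $M$.

Let $v$ be any continuous function on $M$, and let $x$ be a minimum point of $v-w$. Up to an additive constant, the test function $g$ for $w$ at $x$ touches $v$ from below, and $\theta_{\omega'}(\chi_g)(x)\ge\theta+\delta$. So $v$ is not a viscosity supersolution. Since $M$ is compact, $\delta$ does not depend on $x$. By Lemma \ref{algebra}(iii), the same $w$ works after $C^0$-small changes of the data. This proves (ii).

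Finally, suppose that $v\in C^2(M)$ has constant phase $\theta'$ for $\omega'$. By \eqref{angle}, $\theta'\equiv\theta\pmod{2\pi}$. Comparing phases at a maximum and at a minimum of $v-\underline u$ gives $|\theta'-\theta|<\gamma$. So $\theta'=\theta$, which contradicts (ii). This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (a) implies (b). Suppose that (b) holds and (c) fails. By (b) there is a solution $u$ for $\omega$. If $\chi_u$ were a multiple of $\omega$ at every point, then $\chi_u=\tan(\theta/n)\,\omega$, contrary to $[\chi]\notin\R[\omega]$. So Theorem \ref{local} applies, and the form $\omega'$ contradicts (b).

Now assume (c). If $|\theta|\ge(n-2)\frac\pi2$, then (a) follows from Theorem \ref{known}. Otherwise $\chi_v=c\omega$ for some function $v$ and constant $c$. Evaluating \eqref{sub} at a maximum and at a minimum of $\underline u-v$ gives $|(n-1)\arctan c-\theta|<\frac\pi2$. Hence $|n\arctan c-\theta|<\pi$, and \eqref{angle} forces $n\arctan c=\theta$. For any K\"ahler form $\omega'\in[\omega]$, the form $c\omega'\in[\chi]$ is then a solution.
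\end{proof}

\section{Examples: dependence on the metric and singular solutions}

\begin{proof}[Proof of Corollary \ref{cor1}]
Choose a closed real $(1,1)$-form $\beta$ with $[\beta]\notin\R[\omega]$. Consider the equation
\[
\theta_\omega(c\omega+t\beta+\ddb u)=\theta
\]
for $c\in\R$ and $u\in C^{2,\alpha}(M)$ with mean zero. At $t=0$ it has the solution $c=\tan(\theta/n)$, $u=0$. The linearization there is $(\dot c,\dot u)\mapsto(n\dot c+\Delta_\omega\dot u)/(1+c^2)$, which is an isomorphism onto $C^\alpha(M)$. So there is a smooth solution for small $t\ne0$. Its class is not a multiple of $[\omega]$, and Theorem \ref{local} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
On a product of three elliptic curves, let $\eta_1,\eta_2,\eta_3$ be the flat forms of area one on the factors. Take $\omega=\eta_1+\eta_2+\eta_3$, and let $L$ have $c_1(L)=[\eta_1-\eta_2]$. The form $\eta_1-\eta_2$ has eigenvalues $(1,-1,0)$ and phase $0$, which is subcritical. Now apply Theorem \ref{local}(iii).
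\end{proof}

For Theorem \ref{singular} we use the Calabi ansatz, which Jacob-Sheu \cite{JS} and Jacob \cite{Jacob} applied to the LYZ equation. The new feature is that the line bundle has indefinite curvature. The proof is independent of Sections 3 and 4.

\begin{proof}[Proof of Theorem \ref{singular}]
Since $|\theta|<(n-2)\frac\pi2$, we can choose $b_1>b_2>0$ and $c\in\R$ with
\[
\theta=\frac\pi2-\arctan b_1-\arctan b_2+(n-3)\arctan c .
\]
Put $R_j=(1+\ii b_j)^{-1}$. Let $\eta_1,\eta_2$ be Fubini-Study forms on the factors of $\mathbb P^1\times\mathbb P^1$, and let $\eta_3$ be a K\"ahler form on $(\mathbb P^1)^{n-3}$. Let $s$ be the logarithm of the squared fiber norm, normalized so that $\ddb s=\eta_1-\eta_2$. Put $x=a\tanh(s/2)$ with $a>0$ small. For a smooth function $y(x)$ on $[-a,a]$, set $\zeta=x+\ii y(x)$ and
\[
\omega+\ii\chi=(R_1+\zeta)\eta_1+(R_2-\zeta)\eta_2+(1+\ii c)\eta_3+\frac{d\zeta}{ds}\,\ii\partial s\wedge\bar\partial s .
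\]
The terms involving $\zeta$ equal $\ddb\int\zeta\,ds$, and near $s=\pm\infty$ this primitive is $\zeta(\pm a)s$ plus a smooth function of $e^{\mp s}$. So $\omega$ and $\chi$ are smooth and closed on $M$. The form $\omega$ is K\"ahler and does not depend on $y$, and $[\chi]$ depends only on $y(\pm a)$.

The angles $\arctan\lambda_j$ are $\arg(R_1+\zeta)$, $\arg(R_2-\zeta)$, $\arctan y'(x)$, and $\arctan c$ repeated $n-3$ times. If the graph of $y$ is written as $x=\phi(y)$ with $\phi'>0$, then
\begin{equation}\label{ode}
\theta_\omega(\chi)=\theta+F(\phi(y),y)-\arctan\phi'(y),
\end{equation}
where
\begin{align*}
F(x,y)&=\arg(1+\zeta/R_1)+\arg(1-\zeta/R_2)\\
&=(b_1-b_2)x+(b_1+b_2)y^2+O(x^2+|xy|+|y|^3).
\end{align*}
Let $\phi_0$ be the analytic solution of $\phi_0'=\tan F(\phi_0,y)$ with $\phi_0(0)=0$. Then $\phi_0=\frac13(b_1+b_2)y^3+O(y^4)$. For small $a$, it maps an interval $J$ about $0$ bijectively onto $[-a,a]$, and $\phi_0'>0$ on $J\setminus\{0\}$.

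Choose $k\in C_c^\infty(\Int J)$ with $k(0)>0$ and $k'(0)>0$, and put $\phi_\delta=\phi_0+\delta k$. For small $\delta>0$ we have $\phi_\delta'>0$ and $F(\phi_\delta,y)>0$ on $J$. Near $y=0$ this follows from $k,k',F_x>0$, and elsewhere it follows by continuity. Let $y_\delta$ be the inverse of $\phi_\delta$, and let $\chi^\delta$ be the corresponding form. The class $[\chi^\delta]$ is independent of $\delta$, and $\theta_\omega(\chi^\delta)\to\theta$ uniformly by \eqref{ode}. Hence \eqref{angle} holds.

We check \eqref{sub} for $\chi^\delta$. If we omit the angle $\arctan y_\delta'$, the remaining sum is $\theta-\frac\pi2+F$, with $F$ small and positive. The other angles stay away from $\pm\frac\pi2$, so the other inequalities hold for small $\delta$. Fix such a $\delta$ and take $\chi=\chi^\delta$. Then $0$ is a two-sided subsolution.

Let $y_0$ be the inverse of $\phi_0$, and define $u=\int_0^s(y_0-y_\delta)(x)\,ds$. It is smooth and solves \eqref{LYZ} outside the real hypersurface $S=\{s=0\}$. Near $S$ we have
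\[
\chi_u=(\operatorname{Im}R_1)\eta_1+(\operatorname{Im}R_2)\eta_2+c\eta_3+\ddb U,\qquad U=\int_0^sy_0(x)\,ds .
\]
Here $y_0$ is an analytic function of $x^{1/3}$, and $U\sim c'|s|^{4/3}$ with $c'>0$. Thus $u\in C^{1,1/3}\setminus C^2$, and no smooth function touches $u$ from above at a point of $S$.

If $g$ touches $U$ from below at a point of $S$, then $dg=0$ at that point and $g\le0$ on $S$ nearby. So $\ddb g\le0$ on the complex hyperplane $\ker\partial s$. The restriction of the test form to this hyperplane therefore has phase at most
\[
\arg R_1+\arg R_2+(n-3)\arctan c=\theta-\frac\pi2 .
\]
By the interlacing of eigenvalues, its full phase is less than $\theta$. Hence $u$ is a viscosity solution.

Suppose that $v$ is a smooth solution. The set where $u-v$ is maximal is closed and nonempty. It does not meet $S$, since $u$ cannot be touched from above there. By the strong maximum principle it is also open. This contradicts the connectedness of $M$.
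\end{proof}

\section{Further discussion}

The threshold enters the proof only through \eqref{key}. We need $m\ge2$, so that a harmonic function on $\C^m$ can have nonzero complex Hessian, and we need $0<b<\infty$, which means $-(n-2)\frac\pi2<\theta<\frac\pi2$. Together with \eqref{sym}, these phases make up exactly the subcritical range.

The metrics in Theorem \ref{local} are far from $\omega$ on a small set, and we have no control of their curvature. The theorem also concerns only smooth and viscosity solutions. This leaves two questions.

\begin{question}
Suppose that $\omega$ is Ricci-flat. Does a two-sided subsolution give a smooth solution at subcritical phases?
\end{question}

\begin{question}
Under \eqref{angle}, does a two-sided subsolution always give a solution of $\operatorname{Im}\bigl(e^{-\ii\theta}(\omega+\ii\chi_u)^n\bigr)=0$ in a suitable sense of currents?
\end{question}

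\end{document}
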